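# On the permutation spectra of matrices over free group rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a square matrix $A$ over the integral group ring of a free group and an algebraic number $\lambda$, we attach a sheaf on a finite graph. Using metrics on its subsheaves at all places of $\mathbf Q(\lambda)$, we determine when $\lambda$ is an eigenvalue of $A$ in some permutation representation. This answers a question of Ellenberg and Hardt. It also describes, up to finitely many exceptions, the eigenvalues of the finite covers of a finite connected graph without leaves, other than a cycle.

**Contents.** 1. Introduction. 2. Sheaves on graphs. 3. Balanced measures on lattices. 4. Singular loci. 5. Local spectra and permutation spectra.

## 1. Introduction

### 1.1. Introduction

Let $F$ be a free group of finite rank $r$ and let $A\in \mathrm M_n(\mathbf Z[F])$. Each action of $F$ on a finite set turns $A$ into an integer matrix, and we write $\mathrm{Sp}(A)$ for the set of all the eigenvalues so obtained. The eigenvalues of the finite covers of a given finite graph form such a set. Let $\Sigma_\infty(A)\subset\mathbf C$ be the set of eigenvalues of $A$ in finite-dimensional unitary representations of $F$. Let $\Sigma_p(A)\subset\overline{\mathbf Q}_p$ be the set of its eigenvalues in representations $F\to \mathrm{GL}_N(\overline{\mathbf Z}_p)$. We call these two kinds of representations *bounded*. Permutation representations are rational and bounded at every place, so all the conjugates of an element of $\mathrm{Sp}(A)$ lie in these local spectra.

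The difficulty is the converse, since a representation which is bounded at one place is usually unbounded at others. When $A=A^*$, the density theorem of Lubotzky and Shalom [LS04] shows that $\mathrm{Sp}(A)$ is dense in $\Sigma_\infty(A)$, but it does not decide whether a given number occurs. Every totally real algebraic integer is an eigenvalue of some graph [Est92], and even of a tree [Sal15], but these results do not prescribe a graph to be covered.

When $A$ is a linear combination of the generators, the problem goes back to Smyth's conjecture on linear relations between Galois conjugates [Smy86]. Hardt and Yin [HY21] proved a function field analogue. Ellenberg and Hardt [EH25] proved the conjecture over $\mathbf Q$, which determines the rational points of $\mathrm{Sp}(A)$ for such $A$. They then ask about algebraic eigenvalues, and about more complicated elements of the group ring, such as $a+bx+cy+dxy$.

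This article treats that question for all $A$. Let $S$ be the set of terminal subwords, including $1$, of the reduced words occurring in $A$. If $\psi=(\psi_1,\dots,\psi_n)$ is an eigenvector of $A$ in a representation $g$ over a field $k$, its *type* is the subspace of $k^{S\times n}$ formed by the linear relations between the vectors $g(w)\psi_i$, for $w\in S$. Fix $N\geq (r+1)n^2|S|^2+3$, and let $Z_N(\lambda)\subset \mathrm{GL}_N^r$ be the zero set of $\det(\lambda-g(A))$. The main result is the following (§§5.1–5.3).

**Theorem.** *Let $A\in \mathrm M_n(\mathbf Z[F])$.*

*(i) An algebraic number $\lambda$ belongs to $\mathrm{Sp}(A)$ if and only if there is a subspace $T\subset\mathbf Q(\lambda)^{S\times n}$ with the following property: for every embedding $\sigma$ of $\mathbf Q(\lambda)$ in $\mathbf C$ or in some $\overline{\mathbf Q}_p$, the space $T^\sigma$ is the type of a $\sigma(\lambda)$-eigenvector in a bounded representation. There is an algorithm which decides this from $A$ and $\lambda$.*

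*(ii) There is a semialgebraic set $\mathcal E$, nowhere dense in $\Sigma_\infty(A)$ and finite if $A=A^*$, for which the following holds. Suppose that $\lambda$ is algebraic, that it has no conjugate in $\mathcal E$, and that $Z_N(\lambda)$ is geometrically irreducible. Then $\lambda\in\mathrm{Sp}(A)$ if and only if its complex conjugates all lie in $\Sigma_\infty(A)$ and, for every $p$, its $p$-adic conjugates all lie in $\Sigma_p(A)$.*

We give two applications. Let $X$ be a finite connected graph of minimum degree at least $2$ which is not a cycle. With finitely many exceptions, the eigenvalues of its finite covers are exactly the algebraic integers whose conjugates lie in its unitary spectrum (Theorem 5.4.2). For $a+bx+cy+dxy$ with $bcd\neq0$, we obtain an explicit list with no exceptions (Theorem 5.5.1).

The plan of building an almost balanced distribution from local data and then correcting it is that of [EH25]. Here entire joint distributions have to be matched, and some directions can be carried around cycles with no loss of length. We deal with those directions by an induction on dimension (§3). A second difficulty is that membership in the local spectra provides eigenvectors whose types may differ from place to place. We show that, in large dimension, degenerate types occur only in large codimension (§4). This allows the same type to be chosen everywhere.

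Neither hypothesis in (ii) can be dropped (Remark 5.3.4), although Theorem 5.3.1 gives a sufficient condition when $Z_N(\lambda)$ is reducible. We give no bound for the size of the permutation representation.

### 1.2. Notation

Graphs are finite unless otherwise stated, and may have loops and multiple edges. An edge $e$ has two half-edges $e^+$ and $e^-$. A half-edge $h$ has a vertex $v(h)$ and an edge $e(h)$. A *cell* is a vertex or an edge. For a graph with $r$ edges we put $R_N=\mathrm{GL}_N^r$, with one factor for each edge.

All fields have characteristic zero. An *embedding* of a number field means an embedding in $\mathbf C$ or in some $\overline{\mathbf Q}_p$, and the exponent $\sigma$ denotes extension of scalars along $\sigma$. The *bounded* points of $R_N$ are those of $\mathrm U(N)^r$ and of $\mathrm{GL}_N(\overline{\mathbf Z}_p)^r$. For the dimension theory of semialgebraic sets we refer to [BCR98].

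## 2. Sheaves on graphs

### 2.1. Sheaves and their sections

The purpose of this subsection is to fix our language, which is close to that of [Fri15].

A *sheaf* $U$ over $k$ on a graph $X$ consists of a finite-dimensional vector space $U_c$ for each cell $c$, and a linear map $\pi_h:U_{v(h)}\to U_{e(h)}$ for each half-edge $h$. It is *flabby* if all the $\pi_h$ are surjective. We put
$$\chi(U)=\sum_v\dim U_v-\sum_e\dim U_e .$$
For $g\in R_N(k)$, let $H^0(U,g)$ be the kernel of
$$d_g:\bigoplus_v U_v\otimes k^N\to\bigoplus_e U_e\otimes k^N,\qquad (d_gs)_e=(\pi_{e^+}\otimes g_e)s_{v(e^+)}-(\pi_{e^-}\otimes 1)s_{v(e^-)}.$$
Its elements are called *sections*.

If the $g_e$ are permutation matrices, they describe an $N$-sheeted cover of $X$. A section then labels each vertex above $v$ by an element of $U_v$, so that the two ends of each edge above $e$ have the same image in $U_e$. We call this a *section on a finite cover*. The existence of a nonzero one is unaffected by extension or finite restriction of scalars.

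View $s_v$ as a linear map $U_v^*\to k^N$. The equation $d_gs=0$ then reads
$$g_e\circ s_{v(e^+)}\circ\pi_{e^+}^t=s_{v(e^-)}\circ\pi_{e^-}^t. \tag{1}$$
Let $\langle s\rangle_v\subset U_v$ be the annihilator of $\ker s_v$. By (1), the images of these subspaces from the two ends of an edge coincide. They therefore define a flabby subsheaf $\langle s\rangle$, which we call the *span* of $s$.

### 2.2. Metrics

**Definition 2.2.1.** A *metric* on a sheaf $U$ over $\mathbf R$, $\mathbf C$, $\mathbf Q_p$ or $\overline{\mathbf Q}_p$ is a family of norms on the duals $U_c^*$ for which all the $\pi_h^t$ are isometric embeddings. The norms are required to be Euclidean over $\mathbf R$, Hermitian over $\mathbf C$, and ultrametric in the other cases.

A sheaf with a metric is flabby. Over $\mathbf Q_p$, the duals of the unit balls are lattices $L_c\subset U_c$ with $\pi_hL_{v(h)}=L_{e(h)}$, and conversely such lattices give a metric. This is the kind of condition which appears in Vignéras's integrality criterion on the tree [Vig08].

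**Lemma 2.2.2.** *Let $g$ be bounded and let $s\in H^0(U,g)$ be nonzero.*

*(i) The span of $s$ has a metric.*

*(ii) For every $N'\geq\max_v\dim U_v$, there is a bounded $g'\in R_{N'}$ with $H^0(U,g')\neq0$.*

*Proof.* We may replace $U$ by $\langle s\rangle$, so that the $s_v$ are injective. Pull back the standard norm of $k^N$ to each $U_v^*$. By (1), the two norms induced on $U_e^*$ agree. This proves (i).

For (ii) we extend partial isometries, as in [FNT14]. Over $\mathbf C$, choose isometric embeddings $s'_v:U_v^*\to\mathbf C^{N'}$. The two resulting embeddings of $U_e^*$ differ by a unitary matrix $g'_e$, so (1) holds for $(g',s')$.

Over $\overline{\mathbf Q}_p$, the unit ball of $U_v^*$ is a free direct summand of $\overline{\mathbf Z}_p^N$, and the unit ball of each adjacent $U_e^*$ is a direct summand of it. Embed the former as a direct summand of $\overline{\mathbf Z}_p^{N'}$ and conclude in the same way. ∎

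**Lemma 2.2.3.** *Let $U$ be a sheaf over $\mathbf Q$ which has a metric over $\mathbf R$ and over every $\mathbf Q_p$. Then there are lattices $L_c\subset U_c$ and positive definite rational inner products such that $\pi_hL_{v(h)}=L_{e(h)}$ and such that the adjoint of each $\pi_h$ is an isometric embedding.*

*Proof.* The compatibility of quadratic forms on the $U_c^*$ is a system of linear equations with rational coefficients. It has a positive definite real solution, hence a positive definite rational one. We take the dual inner products.

Since $U$ is flabby, an arbitrary family of lattices has the required property at all but finitely many primes. At the remaining primes, we replace it by the lattices given by the metrics. ∎

### 2.3. The sheaf $U(A,\lambda)$

We now translate the problem of the introduction. Write $A=\sum_{w\in S}A_ww$, and let $X$ have one vertex $v$ and one loop for each generator $x$ of $F$. Thus $R_N=\mathrm{Hom}(F,\mathrm{GL}_N)$. Put $S_x=\{w\in S: xw\in S\}$. For $\lambda\in k$, define $U=U(A,\lambda)$ by
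$$U_v=\Big\{f:S\to k^n\ :\ \sum_wA_wf(w)=\lambda f(1)\Big\},\qquad U_x=(k^n)^{S_x},$$
with $(\pi_{x^+}f)(w)=f(w)$ and $(\pi_{x^-}f)(w)=f(xw)$.

The pairs $(w,xw)$ with $w\in S_x$ are the edges of a tree with vertex set $S$. Hence $\sum_x|S_x|=|S|-1$, which gives $\chi(U)\geq0$. It also follows that a section satisfies $f(w)=g(w)f(1)$. Therefore $f\mapsto f(1)$ identifies $H^0(U,g)$ with $\ker(\lambda-g(A))$. The type of an eigenvector is the annihilator in $k^{S\times n}$ of the vertex space of its span.

## 3. Balanced measures on lattices

The aim of this part is to show that the data of Lemma 2.2.3 yield finitely supported positive measures with matching marginals.

### 3.1. Lattice systems

**Definition 3.1.1.** A *lattice system* $\Lambda$ on a graph consists of a sheaf $U$ of Euclidean spaces and, for each cell, a coset $\Lambda_c$ of a full lattice $L_c\subset U_c$, such that:

- the inner product is rational on $L_c$;
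- the adjoint $\iota_h$ of $\pi_h$ is an isometric embedding;
- $\pi_h\Lambda_{v(h)}=\Lambda_{e(h)}$.

Its *dimension* is $\max_c\dim U_c$.

Let $C_0$ and $C_1$ be the spaces of finitely supported real signed measures on $\bigsqcup_v\Lambda_v$ and on $\bigsqcup_e\Lambda_e$. Define $\partial:C_0\to C_1$ by
$$(\partial\nu)_e=(\pi_{e^+})_*\nu_{v(e^+)}-(\pi_{e^-})_*\nu_{v(e^-)}.$$
The elements of $\partial C_0$ are called *boundaries*, and $\nu$ is *balanced* if $\partial\nu=0$. We write $\|\nu\|$ for the total variation of a measure, and $\mathrm{rad}\,\nu$ for the largest norm of a point of its support.

A positive function of $R\geq3$ is *moderate* if it is at most $\exp((\log R)^C)$ for some $C$. Moderate functions are stable under sums, products, and powers with exponent $O(\log R)$.

**Proposition 3.1.2.** *Let $\Lambda$ be a lattice system.*

*(i) Every finite subset of $\bigsqcup_v\Lambda_v$ lies in the support of a balanced measure $\nu\geq0$.*

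*(ii) There are a constant $C$ and a moderate function $m$ such that, for $R\geq3$, every boundary $\beta$ with $\mathrm{rad}\,\beta\leq R$ can be written $\beta=\partial\nu$ with*
$$\nu\geq0,\qquad \mathrm{rad}\,\nu\leq CR,\qquad \|\nu\|\leq m(R)\|\beta\|.$$

Only (i) is used later, but (ii) is needed for the proof, which is by induction on the dimension. Until the end of §3 we fix $\Lambda$ and assume the proposition for all systems of smaller dimension, on all graphs. In dimension zero this assumption is empty.

### 3.2. The link of a direction

In this subsection we attach systems of smaller dimension to an edge $e$ and a unit vector $u\in U_e$. Let $W\subset U_e$ be the smallest subspace containing $u$ which is rational with respect to $L_e$.

Consider the possibly infinite graph whose cells are the pairs $(c,j)$, where $j:W\to U_c$ is a linear isometric embedding. The ends of an edge $(e',j)$ are the vertices $(v(h),\iota_hj)$, for the two half-edges $h$ of $e'$. Let $Y$ be the connected component of $(e,\text{inclusion})$, oriented as $X$ is.

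At a vertex $(v,j)$ of $Y$, a half-edge $h$ at $v$ lifts to $Y$ exactly when $jW\subset\iota_hU_{e(h)}$, and the lift is then unique. Otherwise we say that $(h,j)$ is *outgoing*.

**Lemma 3.2.1.** *The graph $Y$ is finite. If $(c,j)$ and $(c,j')$ are distinct cells of $Y$, then $j(u)\neq j'(u)$. If $(h,j)$ is outgoing, then $|\pi_hj(u)|<1$.*

*Proof.* Let $L_c^\vee\subset U_c$ be the dual lattice. As $\pi_hL_{v(h)}=L_{e(h)}$, we have $y\in L_{e(h)}^\vee$ if and only if $\iota_hy\in L_{v(h)}^\vee$. So every $j$ occurring in $Y$ maps the full lattice $W\cap L_e^\vee$ of $W$ isometrically into $L_c^\vee$. There are finitely many such maps, and they are rational.

The subspaces $\ker(j-j')$ and $j^{-1}(\iota_hU_{e(h)})$ of $W$ are therefore rational. If one of them contains $u$, it is all of $W$. This gives the last two assertions. ∎

The set $\Lambda_W=j^*\Lambda_c\subset W$ does not depend on the cell $(c,j)$ of $Y$, because $(\iota_hj)^*=j^*\pi_h$. For $w\in\Lambda_W$, consider the fibres
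$$\Phi^w_{c,j}=\{x\in\Lambda_c: j^*x=w\}.$$
Along a half-edge of $Y$, the map $\pi_h$ sends the vertex fibre onto the edge fibre. The translate $\Phi^w_{c,j}-j(w)$ is a coset of the full lattice $L_c\cap(jW)^\perp$ in $(jW)^\perp$. These cosets form a lattice system $\Lambda^w$ on $Y$, of smaller dimension than $\Lambda$.

By rationality, the orthogonal projection of $L_c$ on $(jW)^\perp$ contains $L_c\cap(jW)^\perp$ with finite index. Hence only finitely many systems $\Lambda^w$ occur as $w$ varies. In particular, Proposition 3.1.2(ii) holds for all of them with the same $C$ and $m$.

### 3.3. Shrinking a boundary

We now use the links to move a boundary towards the origin by means of positive measures.

**Lemma 3.3.1.** *Given $e$ and $u$, there are $\varepsilon>0$, $\theta_u<1$ and a moderate function $m$ with the following property. For $R$ large enough and every boundary $\beta$ with $\mathrm{rad}\,\beta\leq R$, there is $\nu\geq0$ such that*
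$$\mathrm{rad}\,\nu\leq2R,\qquad\|\nu\|\leq m(R)\|\beta\|,\qquad\partial\nu=\beta|_B+\beta'.$$
*Here $\mathrm{rad}\,\beta'\leq\theta_uR$, and the set $B$ contains all $y\in\Lambda_e$ with $|y|\leq R$ and $|y-Ru|<\varepsilon R$.*

*Proof.* Let $w$ range over the points of $\Lambda_W$ with $|w-Ru|<\varepsilon R$, and let $(e',j)$ range over the edges of $Y$. Put
$$B^w_{e',j}=\{y\in\Phi^w_{e',j}:|y|\leq R\},$$
and let $B$ be the union of these sets. It contains the required points.

For $y\in B^w_{e',j}$ we have
$$|y-j(w)|^2=|y|^2-|w|^2\leq2\varepsilon R^2,$$
so $y$ is within $(\varepsilon+\sqrt{2\varepsilon})R$ of $Rj(u)$. By Lemma 3.2.1, the sets $B^w_{e',j}$ are pairwise disjoint if $\varepsilon$ is small.

Restricting $\beta$ to the fibres over $w$, and translating, gives an element $\beta^w$ of $C_1(\Lambda^w)$ of radius at most $\sqrt{2\varepsilon}R$. It is a boundary: if $\beta=\partial\tau$, then $\beta^w$ is the boundary of the family of restrictions of $\tau$ to the vertex fibres over $w$. By the induction hypothesis, as soon as $\sqrt{2\varepsilon}R\geq3$, we can write $\beta^w=\partial\nu^w$ with
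$$\nu^w\geq0,\qquad\mathrm{rad}\,\nu^w\leq C\sqrt{2\varepsilon}R,\qquad\|\nu^w\|\leq m(R)\|\beta^w\|.$$
The constant $C$ does not depend on $\varepsilon$.

Translate the $\nu^w$ back, regard them as measures on $\bigsqcup_v\Lambda_v$, and let $\nu$ be their sum. By disjointness, $\|\nu\|\leq m(R)\|\beta\|$, and the half-edges of $Y$ contribute exactly $\beta|_B$ to $\partial\nu$. Let $\beta'$ be the contribution of the outgoing half-edges.

The part of $\nu$ which comes from $(v,j)$ is supported within $\delta R$ of $Rj(u)$, where $\delta=\varepsilon+C\sqrt{2\varepsilon}$. Its image under an outgoing $\pi_h$ has radius at most $(|\pi_hj(u)|+\delta)R$. By Lemma 3.2.1, it remains only to take $\varepsilon$ small enough. ∎

**Lemma 3.3.2.** *There are $R_0\geq3$ and a moderate function $m$ such that, for $R\geq3$ and every boundary $\beta$ of radius at most $R$, there is $\nu\geq0$ with*
$$\mathrm{rad}\,\nu\leq2R,\qquad\|\nu\|\leq m(R)\|\beta\|,\qquad\mathrm{rad}(\beta-\partial\nu)\leq R_0.$$

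*Proof.* Finitely many of the open balls of centre $u$ and radius $\varepsilon$ given by Lemma 3.3.1 cover the unit spheres of all the $U_e$. They then cover the shells $\{\theta\leq|y|\leq1\}$ for some $\theta\in(0,1)$, which we take larger than the corresponding $\theta_u$. Choose $R_0$ so that Lemma 3.3.1 applies to each of these balls when $R\geq R_0$.

Apply that lemma for each ball in turn, replacing $\beta$ each time by $\beta-\partial\nu$. Outside radius $\theta R$, each step erases part of $\beta$ and creates nothing. At the end the radius is at most $\theta R$, and total variations have been multiplied by a moderate function.

Repeat with $\theta R,\theta^2R,\dots$ in place of $R$. After $O(\log R)$ rounds the radius is at most $R_0$, and the total loss is still moderate. ∎

### 3.4. Gaussian measures

*Proof of Proposition 3.1.2.* The boundaries of radius at most $R_0$ form a finite-dimensional space $B_0$. Choose a linear map $\tau:B_0\to C_0$ with $\partial\tau=\mathrm{id}$. All its values are supported in one finite set $P$.

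For $t$ large, define a measure on $\Lambda_c$ by
$$\gamma_c(x)=\mathrm{covol}(L_c)\,t^{-\dim U_c}\exp(-\pi|x|^2/t^2).$$
Let $h$ be a half-edge with vertex $v$ and edge $e$, and put $M=L_v\cap\ker\pi_h$. The fibre of $\pi_h$ over $y\in\Lambda_e$ is $\iota_hy+z+M$ for some $z\in\ker\pi_h$. Moreover $\mathrm{covol}(L_v)=\mathrm{covol}(L_e)\,\mathrm{covol}(M)$. Poisson summation therefore gives
$$((\pi_h)_*\gamma_v)(y)=\gamma_e(y)\sum_{\xi\in M^\vee}e^{-\pi t^2|\xi|^2+2\pi i\langle\xi,z\rangle}=\gamma_e(y)\big(1+O(e^{-\kappa t^2})\big)$$
for some $\kappa>0$, uniformly in $y$.

The total masses of the $\gamma_c$ are bounded, and their masses outside radius $t^2$ are $O(e^{-\pi t^2/2})$. Let $\gamma\in C_0$ be the family of the $\gamma_v$ truncated at radius $t^2$. After decreasing $\kappa$, we have $\|\partial\gamma\|=O(e^{-\kappa t^2})$.

Lemma 3.3.2, applied to $-\partial\gamma$ with $R=t^2$, gives $\nu\geq0$ such that $\beta_0=\partial(\gamma+\nu)$ lies in $B_0$. As $m$ is moderate, $\|\beta_0\|=O(e^{-\kappa t^2/2})$. The measure
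$$\gamma+\nu-\tau(\beta_0)$$
is balanced. On any fixed finite set containing $P$, the values of $\gamma$ are bounded below by a negative power of $t$, whereas $\tau(\beta_0)$ is exponentially small. For large $t$, the measure is thus nonnegative everywhere and positive on that set. This proves (i).

For (ii), fix a balanced $\nu_0\geq0$ which is positive on $P$. For a large enough constant $C'$, every $\beta_0\in B_0$ is the boundary of the nonnegative measure $\tau(\beta_0)+C'\|\beta_0\|\nu_0$. Together with Lemma 3.3.2, this gives (ii). ∎

## 4. Singular loci

Lemma 2.2.2 only provides a metric on the span of a section. The aim of this part is to show that, under suitable hypotheses, this span can be taken to be the whole sheaf.

### 4.1. Stable sheaves

Here the field is algebraically closed. We put
$$Z_N(U)=\{g\in R_N:H^0(U,g)\neq0\},\qquad N_0(U)=3+\sum_c(\dim U_c)^2.$$
If $\chi(U)=0$, then $Z_N(U)$ is the zero set of $\det d_g$.

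**Definition 4.1.1.** A sheaf $U$ is *stable* if $\chi(U)=0$ and every flabby subsheaf $U'$ other than $0$ and $U$ has $\chi(U')<0$.

This is a weak form of King's stability [Kin94]. It is preserved by extension of algebraically closed fields, because the flabby subsheaves of given dimensions form a locally closed subset of a product of Grassmannians. Assertion (ii) below is an analogue of the irreducibility theorem for linear pencils in [HKV18].

**Proposition 4.1.2.** *Let $U$ be stable and let $N\geq N_0(U)$.*

*(i) There is a closed subset $D\subset R_N$ of codimension at least $3$ such that, for $g\notin D$, every nonzero $s\in H^0(U,g)$ has span $U$.*

*(ii) The set $Z_N(U)$ is empty or is an irreducible hypersurface.*

*Proof.* Fix a flabby subsheaf $U'$, and consider the pairs $(g,s)$ with $s\in H^0(U,g)$ and $\langle s\rangle=U'$. Each $s_v$ is an arbitrary injection of $U_v'^*$ in $k^N$. Once these are chosen, (1) prescribes $g_e$ on a subspace of dimension $\dim U'_e$. The pairs thus form an open subset of an affine bundle over an irreducible base, of total dimension
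$$N\sum_v\dim U'_v+\sum_e(N^2-N\dim U_e')=rN^2+N\chi(U').$$
The subsheaves $U'$ vary in a family of dimension at most $N_0(U)-3$. By stability, the pairs whose span is neither $0$ nor $U$ form a set of dimension at most $rN^2-3$. We take for $D$ the closure of its image in $R_N$.

The pairs with span $U$ form an empty or irreducible variety. Its image in $R_N$ has dimension less than $rN^2$, as $s$ can be rescaled. So $\det d_g$ is not identically zero, and all the components of $Z_N(U)$ are hypersurfaces. None of them lies in $D$, hence there is at most one. ∎

**Proposition 4.1.3.** *Suppose that $\chi(U)\geq0$ and that $Z_N(U)\neq R_N$ for some $N$. Then $U$ has a filtration with stable quotients $U_i$, and $Z_{N'}(U)=\bigcup_iZ_{N'}(U_i)$ for every $N'$.*

*Proof.* A subsheaf with $\chi>0$ would have a nonzero section for every $g$. So all subsheaves have $\chi\leq0$, and $\chi(U)=0$. Take a maximal chain of subsheaves with $\chi=0$. By maximality, its successive quotients are stable. In adapted bases, $d_g$ is block triangular with square diagonal blocks, and its determinant is the product of theirs. ∎

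### 4.2. From $Z_N(U)$ to a metric on $U$

**Proposition 4.2.1.** *Let $U$ be stable and let $N\geq N_0(U)$. Then $U$ has a metric in each of the following cases:*

*(i) the field is $\overline{\mathbf Q}_p$, and $Z_N(U)$ has a bounded point;*

*(ii) the field is $\mathbf C$, and $Z_N(U)\cap \mathrm U(N)^r$ has real dimension at least $rN^2-2$.*

*Proof.* By Proposition 4.1.2 and Lemma 2.2.2, it suffices to find a bounded point of $Z_N(U)\smallsetminus D$.

In case (i), this set is a nonempty Zariski open subset of the irreducible variety $Z_N(U)$. The field being algebraically closed, it is dense in $Z_N(U)$ for the $p$-adic topology. It therefore meets the nonempty open set of bounded points.

In case (ii), note that $\mathrm U(N)^r$ is the set of real points of a real form of $R_N$. The dimension of a semialgebraic set is that of its Zariski closure. So $D\cap\mathrm U(N)^r$ has real dimension at most $rN^2-3$, and cannot contain all the unitary points of $Z_N(U)$. ∎

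## 5. Local spectra and permutation spectra

In this part we combine §§3 and 4 to prove the theorem of the introduction and its two applications.

### 5.1. From metrics to finite covers

**Theorem 5.1.1.** *Let $U$ be a sheaf over a number field $K$. The following conditions are equivalent:*

*(i) $U$ has a nonzero section on a finite cover;*

*(ii) $U$ has a nonzero subsheaf $U'$ over $K$ such that $U'^\sigma$ has a metric for every embedding $\sigma$;*

*(iii) regarded as a sheaf over $\mathbf Q$, $U$ has a nonzero subsheaf with a metric over $\mathbf R$ and over every $\mathbf Q_p$.*

*Proof.* If (i) holds, the span of the section satisfies (ii), by Lemma 2.2.2.

If (ii) holds, then $U'\otimes_{\mathbf Q}\mathbf C$ and $U'\otimes_{\mathbf Q}\overline{\mathbf Q}_p$ are direct sums of sheaves $U'^\sigma$, so they have metrics. Restricting the norms to the real or $\mathbf Q_p$-rational linear forms gives (iii).

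Assume (iii). Lemma 2.2.3 provides a lattice system with $\Lambda_c=L_c$. Proposition 3.1.2 provides a balanced $\nu\geq0$ whose support contains a nonzero vector. The equations $\partial\nu=0$ have rational coefficients, so we may take $\nu$ integer valued with the same support.

We finish with the matching argument of [Smy86]. Above each vertex $v$, place $\nu_v(x)$ vertices labelled $x$, for every $x\in L_v$. Let $e$ be an edge and let $y\in L_e$. Since $\nu$ is balanced, the number of vertices above $v(e^+)$ whose label maps to $y$ under $\pi_{e^+}$ equals the corresponding number for $e^-$. Join these two sets by a bijection, for each $e$ and each $y$. The result is a finite cover, on which the labels form a nonzero section. ∎

**Corollary 5.1.2.** *The criterion in part (i) of the theorem of §1.1 holds.*

*Proof.* If $\lambda\in\mathrm{Sp}(A)$, take for $T$ the type of an eigenvector defined over $\mathbf Q(\lambda)$ in a permutation representation.

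Conversely, let $T$ be given. By §2.3, after each embedding its annihilator becomes the vertex space of the span of a nonzero section of $U(A,\lambda)^\sigma$ at a bounded point. The annihilator is thus the vertex space of a nonzero flabby subsheaf of $U(A,\lambda)$. This subsheaf has a metric at every embedding by Lemma 2.2.2, and Theorem 5.1.1 applies. ∎

### 5.2. An algorithm

We use the following classical facts. The first-order theories of $\mathbf R$ and of $\mathbf Q_p$ are decidable, uniformly in $p$. In each of these fields, the algebraic numbers form an elementary subfield. See [BCR98] and [PR84] for these results, which go back to Tarski and to Ax, Kochen and Ershov.

**Proposition 5.2.1.** *It is decidable whether a sheaf over a number field has a nonzero section on a finite cover.*

*Proof.* Regard the sheaf $U$ as a sheaf over $\mathbf Q$. Let $\ell$ be a prime or $\infty$, with $\mathbf Q_\infty=\mathbf R$.

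If two subsheaves $U'$ and $U''$ of $U\otimes\mathbf Q_\ell$ have metrics, then so does their sum, whose dual embeds in $U'^*\oplus U''^*$. Hence there is a largest subsheaf $U^{(\ell)}$ with a metric. Having a metric is a first-order condition, expressed by positive definite matrices or by bases of lattices. So $U^{(\ell)}$ is definable without parameters, and the entries of its reduced echelon bases are algebraic. They can be found by enumerating the algebraic elements of $\mathbf Q_\ell$ and testing each one. Linear algebra in a number field then yields the rational subsheaf $U\cap U^{(\ell)}$.

Now repeat the following steps.

1. Replace $U$ by its largest flabby subsheaf. To find it, replace each $U_e$ by the intersection of the two images in it, replace each $U_v$ by the intersection of the preimages of the new edge spaces, and iterate.
2. Choose lattices in the $U_c$, and list the finitely many primes at which they do not define a metric.
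3. Compute $U^{(\ell)}$ at these primes and at $\infty$. If it always equals $U\otimes\mathbf Q_\ell$, stop. Otherwise replace $U$ by $U\cap U^{(\ell)}$ for a place where it does not.

The total dimension drops at each repetition, so the procedure stops. No step discards a section on a finite cover, because its span has metrics everywhere. By Theorem 5.1.1, a nonzero section exists if and only if the final sheaf is nonzero. ∎

### 5.3. The spectral criterion

The purpose of this subsection is to remove the types from the local conditions.

**Theorem 5.3.1.** *Let $U$ be a sheaf over a number field $K$ with $\chi(U)\geq0$, and let $N\geq N_0(U)$. Let $Z$ be a geometrically irreducible component of $Z_N(U)$ defined over $K$. Suppose that:*

- *$Z^\sigma$ has a bounded point for every $p$-adic embedding $\sigma$;*
- *$Z^\sigma\cap\mathrm U(N)^r$ has dimension at least $rN^2-2$ for every complex embedding $\sigma$.*

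*Then $U$ has a nonzero section on a finite cover.*

*Proof.* If $Z=R_N$, the trivial cover will do. Otherwise, Propositions 4.1.2 and 4.1.3 show that $Z=Z_N(U_i)$ for one of the stable quotients $U_i$. Enlarge $K$ so that $U_i$ is defined over it.

By Proposition 4.2.1, $U_i$ has a metric at every embedding. By Theorem 5.1.1, some $Z_{N'}(U_i)$ contains a family of permutation matrices. By Proposition 4.1.3, so does $Z_{N'}(U)$. ∎

**Lemma 5.3.2.** *Let $M$ be a continuous semialgebraic map from $\mathrm U(N)^r$ to a space of square complex matrices, and let $\Sigma$ be the set of all the eigenvalues of the $M(g)$. Let $\mathcal E$ be the set of $\lambda\in\Sigma$ for which*
$$\dim\{g:\det(\lambda-M(g))=0\}<rN^2-2 .$$
*Then $\mathcal E$ is semialgebraic and nowhere dense in $\Sigma$. It is finite if $\Sigma\subset\mathbf R$.*

*Proof.* Dimensions of fibres are semialgebraic functions, so $\mathcal E$ is semialgebraic. It therefore suffices to show that its interior in $\Sigma$ is empty.

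Suppose that an open disc $\Delta$ meets $\Sigma$ and that $\Delta\cap\Sigma\subset\mathcal E$. By continuity of eigenvalues, the set of $g$ for which $M(g)$ has an eigenvalue in $\Delta$ is open and nonempty. But it is the union of a semialgebraic family of sets of dimension less than $rN^2-2$, over a base of dimension at most $2$. This is a contradiction.

Finally, a semialgebraic subset of $\mathbf R$ containing no open interval is finite. ∎

**Corollary 5.3.3.** *Part (ii) of the theorem of §1.1 holds.*

*Proof.* The integer $N$ fixed in §1.1 is at least $N_0(U(A,\lambda))$ for every $\lambda$. By Lemma 2.2.2(ii), all the points of $\Sigma_\infty(A)$ and of $\Sigma_p(A)$ already occur in dimension $N$. Take for $\mathcal E$ the set given by Lemma 5.3.2 for $M(g)=g(A)$.

The local conditions are necessary, as observed in the introduction. Under the hypotheses of (ii), they imply those of Theorem 5.3.1 for $Z=Z_N(\lambda)$. ∎

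**Remark 5.3.4.** An exceptional set is needed, by an observation of Speyer reported in [HY21]. The algebraic integer $\lambda=(1+\sqrt{-15})/2$ satisfies all the local conditions for $A=x+y$. However $|\lambda|=2$, so a unitary eigenvector satisfies $x\psi=y\psi=(\lambda/2)\psi$, and $\lambda/2$ is not a root of unity.

Irreducibility is needed as well. Put $s=x+x^{-1}+y+y^{-1}$, and let
$$A_1=\begin{pmatrix}s&1\\1&0\end{pmatrix},\qquad A_2=x+x^{-1}.$$
As $3-1/3$ lies in $(-4,4)$, the number $3$ is an eigenvalue of $A_1$ on a real hypersurface of $\mathrm U(N)^2$. It is not in $\Sigma_3(A_1)$, since $A_1$ is invertible over $\mathbf Z[F]$. It lies in every $\Sigma_p(A_2)$, but not in $\Sigma_\infty(A_2)$. So $3$ satisfies all the local conditions for $A_1\oplus A_2$, lies outside $\mathcal E$, and is not in $\mathrm{Sp}(A_1\oplus A_2)$.

### 5.4. The covers of a graph

Here we verify stability and the $p$-adic conditions for adjacency matrices. Let $X$ be a connected graph, not a cycle, whose vertices all have degree at least $2$.

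For $\lambda\in k$, define a sheaf $U$ by
$$U_v=\Big\{(f,(f_h)_{v(h)=v}):\sum_hf_h=\lambda f\Big\},\qquad U_e=k^2,$$
with $\pi_{e^+}=(f,f_{e^+})$ and $\pi_{e^-}=(f_{e^-},f)$. One should think of $f$ as the value at $v$ and of $f_h$ as the value across $h$. We have $\chi(U)=0$. The space $H^0(U,g)$ is the $\lambda$-eigenspace of the adjacency matrix twisted by $g$, which is Hermitian when $g$ is unitary.

Let $\Sigma_\infty(X)$ be the set of eigenvalues of all these Hermitian matrices. For $1\leq i\leq|V(X)|$, the $i$-th *band* of $X$ is the interval swept out by the $i$-th smallest eigenvalue as $g$ ranges over $\mathrm U(1)^r$.

Induced subtrees intervene in the next lemma, as they do in the study of the point spectrum of universal covers [Aom91], [BGM20].

**Lemma 5.4.1.** *If $\lambda$ is not an eigenvalue of an induced subtree of $X$, then $U$ is stable.*

*Proof.* Let $U'\neq0$ be a flabby subsheaf. Call a vertex $v$ *active* if the coordinate $f$ is nonzero on $U'_v$. By flabbiness, each of the two coordinates is nonzero on $U'_e$ exactly when the corresponding end of $e$ is active. In particular there is an active vertex. An edge with no active end has dimension $0$, and an edge with exactly one has dimension $1$.

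Suppose that an inactive vertex $v$ is joined to active vertices by $n_v$ edges. The relation $\sum f_h=0$ gives $\dim U'_v\leq\max(n_v-1,0)$. So $v$ and these edges contribute at most $-1$ to $\chi(U')$ if $n_v>0$, and $0$ otherwise.

For an active vertex $v$, let $m_v$ be the number of its half-edges lying in edges of dimension $2$. For each of its other half-edges, $f_h$ is a multiple of $f$ on $U'_v$. Hence $\dim U'_v=1$ if $m_v=0$. If $m_v>0$, the defining relation gives $\dim U'_v\leq m_v$. It follows that a component $Y$ of the subgraph induced on the active vertices contributes at most
$$\#\{v\in Y:m_v=0\}-\#\{e\in Y:\dim U'_e=1\}. \tag{2}$$

We claim that (2) is at most $0$. If $Y$ has vertices with $m_v>0$, take a spanning forest of $Y$ rooted at them. It assigns to each other vertex its own edge of dimension $1$, which proves the claim in this case. If $Y$ has no such vertex, then (2) is positive only when $Y$ is a tree. In that case all the spaces of $U'$ on $Y$ are lines and the maps are isomorphisms, so $U'$ has a nonzero section on $Y$. The values across edges leaving $Y$ vanish. This section is therefore a $\lambda$-eigenvector of $Y$, contrary to the hypothesis.

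Thus $\chi(U')<0$ unless all the vertices are active, that is, unless $Y=X$. In this last case, each vertex with $m_v=0$ has at least two half-edges in edges of dimension $1$. So (2) can vanish only if those edges form cycles which are components of $X$, and hence only if there are none. Then $U'_e=U_e$ for every $e$, and $\chi(U')<0$ unless $U'=U$. ∎

**Theorem 5.4.2.** *Let $X$ be a finite connected graph of minimum degree at least $2$ which is not a cycle.*

*(i) With finitely many exceptions, an algebraic number is an eigenvalue of a finite cover of $X$ if and only if it is an algebraic integer all of whose conjugates lie in $\Sigma_\infty(X)$.*

*(ii) Let $\lambda$ be an algebraic integer which is not an eigenvalue of an induced subtree of $X$. If each conjugate of $\lambda$ lies in the interior of some band, then $\lambda$ is an eigenvalue of a finite connected cover of $X$.*

*Proof.* The conditions in (i) are clearly necessary. Let $\lambda$ be an algebraic integer. Every vertex has a second half-edge, so the maps $\pi_h$ are surjective on vectors with coordinates in $\mathbf Z[\lambda]$. This gives metrics at all the $p$-adic embeddings.

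Fix $N\geq N_0(U)$, a bound which does not depend on $\lambda$. If $\lambda$ is not an eigenvalue of an induced subtree, then neither are its conjugates. By Lemma 5.4.1, Proposition 4.2.1 and Theorem 5.1.1, it suffices to show that each conjugate is an eigenvalue on a subset of $\mathrm U(N)^r$ of codimension at most $2$.

For (i), Lemmas 2.2.2(ii) and 5.3.2 show that this holds for all but finitely many points of $\Sigma_\infty(X)$.

For (ii), suppose that $\sigma(\lambda)$ is interior to the $i$-th band. The $iN$-th smallest eigenvalue is a continuous semialgebraic function on the connected manifold $\mathrm U(N)^r$. At scalar points it takes values on both sides of $\sigma(\lambda)$. Its level set at $\sigma(\lambda)$ thus separates the manifold, and has codimension at most $1$. Finally, we keep a component of the cover on which the eigenvector is nonzero. ∎

**Remark 5.4.3.** Theorem B of [Ab26] states that the spectrum of every unitary lift of a finite graph is contained in that of its maximal abelian cover. By that result, which is not used above, $\Sigma_\infty(X)$ is the union of the bands. The exceptions in (i) are then among the eigenvalues of induced subtrees and the conjugates of the endpoints of the bands. Each of them can be decided by Proposition 5.2.1.

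### 5.5. The case of $a+bx+cy+dxy$

We end with the element proposed in [EH25], for which the boundary cases can also be made explicit.

**Theorem 5.5.1.** *Let $a,b,c,d\in\mathbf Z$ with $bcd\neq0$, let $\lambda$ be algebraic, and put $\alpha=a-\lambda$. Then $\lambda\in\mathrm{Sp}(a+bx+cy+dxy)$ if and only if one of the following holds.*

*(i) We have $\lambda=a+b\xi+c\zeta+d\xi\zeta$ for some roots of unity $\xi$ and $\zeta$.*

*(ii) We have $\alpha d\neq bc$. At every finite place of $\mathbf Q(\lambda)$, the maximum of $|\alpha|,|b|,|c|,|d|$ is attained at least twice. At every complex embedding, the number $q=|\alpha|^2+c^2-b^2-d^2$ satisfies $q=0$ or $|q|<2|bd-c\alpha|$.*

*Proof.* The eigenvector equation can be written $x(b\psi+d\,y\psi)=-(\alpha\psi+c\,y\psi)$. So we may use the sheaf with $U_v=k^2$, with coordinates $s$ and $t$, and $U_x=U_y=k$, where
$$\pi_{y^+}=s,\qquad\pi_{y^-}=t,\qquad\pi_{x^+}=bs+dt,\qquad\pi_{x^-}=-(\alpha s+ct).$$
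Condition (i) is plainly sufficient. By Theorem 5.1.1, it remains to examine the nonzero subsheaves which have metrics everywhere.

Suppose first that the vertex space of such a subsheaf is a line. On this line $t=\zeta s$, where $\zeta$ has absolute value $1$ at every place and is therefore a root of unity. In the same way $\pi_{x^-}=\xi\pi_{x^+}$ for a root of unity $\xi$, where we take $\xi=1$ if both maps vanish. This gives (i).

A metric on $U$ itself is a norm on $U_v^*$ such that
$$\|s\|=\|t\|,\qquad\|bs+dt\|=\|\alpha s+ct\|.$$
If $\alpha d=bc$, a Hermitian solution forces $c=\pm d$, and then (i) holds with $\xi=-c/d$. Assume from now on that $\alpha d\neq bc$, and normalize $\|s\|=\|t\|=1$.

Over $\mathbf C$, the norm is determined by $z=\langle s,t\rangle$, with $|z|<1$. The second equation becomes $q=2\,\mathrm{Re}((bd-c\alpha)z)$. It has a solution exactly under the archimedean condition of (ii).

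Over $\overline{\mathbf Q}_p$, the second equation is impossible if one coefficient is strictly larger than the other three. Suppose conversely that the maximum is attained twice. If $\max(|b|,|d|)=\max(|\alpha|,|c|)$, take the supremum norm in the basis $s,t$.

Otherwise, by symmetry between the two pairs, we may assume that $|b|=|d|>\max(|\alpha|,|c|)$. Put $s'=s+(d/b)t$, and take the norm for which $t$ and $s'$ are orthogonal, with
$$\|t\|=1,\qquad\|s'\|=|bc-\alpha d|/|b|^2<1 .$$
Then $\|s\|=1$. Both $bs+dt=bs'$ and $\alpha s+ct=\alpha s'+b^{-1}(bc-\alpha d)t$ have norm $|bc-\alpha d|/|b|$, as required. ∎
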